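# Incrementally Verifiable Computation from Random Oracles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Incrementally verifiable computation (IVC) lets a prover keep a short proof of a long computation up to date as the computation runs. Valiant's conjecture states that a random oracle alone does not suffice for IVC. This paper shows that the conjecture is false for deterministic computations, the setting in which it was posed. We construct an unconditionally secure scheme whose proof length, update time and verification time for $T$ iterations of a circuit $F$ are $\mathrm{poly}(\lambda,|F|)\cdot 2^{O((\log T)^{2/3})}$. This is one fixed polynomial for all $T\le\lambda^{\sqrt{\log\lambda}}$. Accepted proofs can be extended even when they come from an adversary. We also show that, if one-way functions exist, the conjecture is true for nondeterministic computations with straight-line knowledge soundness. Earlier impossibility results required zero knowledge or a prover that can recognize fresh oracle queries.

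## 1 Introduction

An *incrementally verifiable computation* (IVC) [Val08] is a computation in which every state comes with a short proof that it was reached correctly. Each proof is computed from the previous state and proof, without access to the rest of the history. A long computation can therefore pass from one party to another, and each party can check its inheritance before continuing.

Valiant built IVC by recursively composing succinct arguments, so that each proof attests that earlier proofs were accepted. His verifier calls a random oracle, and the recursion must treat that oracle as a small circuit. The statement that this defect is unavoidable, so that IVC does not exist in the standard random oracle model without computational assumptions, is known as *Valiant's conjecture*.

Subsequent work has supported the conjecture. Barbara, Chiesa and Guan [BCG24] showed that no succinct argument can certify computations that themselves call the oracle, which rules out generic recursion. Hall-Andersen and Nielsen [HN23] proved the conjecture for schemes that receive a long witness one step at a time and are either zero-knowledge or able to recognize fresh oracle queries.

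However, these results leave two questions open. First, Valiant's computations are deterministic and have no witness. Second, even with a witness, a scheme need not have either of the extra properties. In this paper we address both questions, and the answers differ.

- **Deterministic computations.** IVC exists in the random oracle model, unconditionally, against adversaries that make $2^\lambda$ queries. A single polynomial in $\lambda$ and $|F|$ bounds all costs for every polynomial, and some superpolynomial, number of steps (Theorem 4.1).
- **Nondeterministic computations.** If one-way functions exist, a scheme with a straight-line extractor, $\ell$-bit configurations and $q$ verifier queries must have $q\ell^2=\Omega(T)$ (Theorem 5.1). No further property of the scheme is needed.

The difference is that a deterministic computation can be replayed and run ahead of time. While it moves through a block of steps, our prover makes several passes over that block and has a proof ready when the block ends. Partial results of these passes are certified in the same way on shorter blocks, so no proof ever refers to the oracle. A witness cannot be replayed, and an adversary can exploit this to forget part of it.

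After fixing notation (Section 2), we give a variant of the interactive proof of Chen, Hong, Kalai and Xi [CHKX26] whose messages have a restricted algebraic form (Section 3). We use that form to construct IVC (Section 4). Next, we prove the impossibility result (Section 5). Finally, we compare with earlier work (Section 6).

## 2 Background

### 2.1 Incrementally Verifiable Computation

Let $H:\{0,1\}^*\to\{0,1\}$ be a uniformly random function. Fix a security parameter $\lambda$, a time bound $T$ and a size bound $S$. A scheme consists of two oracle algorithms. Both know these parameters, a circuit $F$ with at most $S$ wires, and an initial state $x_0$. Write $x_t=F^t(x_0)$ and let $\pi_0$ be empty. The algorithm $\mathsf{Update}$ maps $(t,x_t,\pi_t)$ to $\pi_{t+1}$. The algorithm $\mathsf{Verify}$ accepts or rejects $(t,y,\pi)$, where $t\le T$.

The scheme is *complete* if every honest proof is accepted. An accepted tuple $(F,x_0,t,y,\pi)$ is *false* if $y\ne F^t(x_0)$. It is *stuck* if honest updates starting from it reach a rejected proof by time $T$. Soundness asks that false tuples be hard to find. We ask the same of stuck tuples, so that an untrusted party cannot sabotage its successors.

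### 2.2 Arithmetization

Write $F$ as a circuit with $D=O(S)$ layers of equal width $O(S)$, made of copy and NAND gates, in which one wire carries the constant 1. In characteristic 2, a NAND gate adds the product of its inputs to this wire. Layer $i$ is thus a quadratic map $F_i$ with $F_i(0)=0$. Define
$$G(u_0,\dots,u_{D-1})=(F_D(u_{D-1}),F_1(u_0),\dots,F_{D-1}(u_{D-2})).$$
Up to padding, $G^D$ maps $(x,0,\dots,0)$ to $(F(x),0,\dots,0)$. It therefore suffices to handle $DT$ iterations of a quadratic map $G:\mathbb F^s\to\mathbb F^s$ with $s=O(S^2)$.

**Parameters.** Let $m\ge4$ be least with $2^{m^3}>DT$, and put
$$\beta=m^2,\qquad b=2^\beta,\qquad k=m\beta,\qquad \Delta=b^2 .$$
Then $b^m>DT$, $\beta\ge 2m+4$ and $2k\le b$. We call a time or size *efficient* if it is bounded by a fixed polynomial in $\lambda$, $S$ and $b$. Every efficient quantity is at most $\mathrm{poly}(\lambda,S)\cdot2^{O((\log T)^{2/3})}$.

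An efficient repetition count $\rho$ is fixed in Section 4.3. Put $\eta=2^{-\rho}b^{-2}$. We take $\mathbb F=\mathrm{GF}(2^f)$ with $f=\Theta(k\Delta+\rho)$, large enough that each probability of the form $(2^{k\Delta}+k^{O(1)})/|\mathbb F|$ below is at most $\eta$. Choosing $f=2\cdot3^i$ gives the explicit irreducible polynomial $X^f+X^{f/2}+1$.

**Tables and claims.** A *table* is a map $M$ from an affine subspace $A\subseteq\mathbb F_2^n$, with $n\le k$, to vectors over $\mathbb F$. Its values are its *rows*. We identify bit strings with the integers they represent. Put
$$\mathrm{eq}(z,p)=\prod_i(1+z_i+p_i),\qquad \widetilde M(z)=\sum_{p\in A}\mathrm{eq}(z,p)M(p).$$
Thus $\widetilde M$ is the multilinear extension of $M$, padded with zeros outside $A$. Affine maps over $\mathbb F_2$ extend to affine maps over $\mathbb F$. In particular, the indicator $1_A$ is a product of at most $n$ affine forms.

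A *claim* is a pair $(\Phi,v)$, where $\Phi$ is a polynomial map given by an arithmetic circuit. It holds for $M$ if $\sum_{p\in A}\Phi(p,M(p))=v$. It is *linear* if $\Phi(p,u)=W(p)u$ for a matrix $W$ of polynomials, called its *weight*. A *point claim* states that $\widetilde M(z)=v$. Claims are conjoined by concatenation. A claim about a restriction of $M$ becomes a claim about $M$ when multiplied by an indicator.

### 2.3 Standard Tools

A *reduction* is a public-coin protocol in which the verifier, who never sees a table, starts with a claim and either rejects or outputs another claim. In all our reductions, the honest prover turns true claims into true claims. A prover *escapes* if the verifier does not reject and outputs a true claim.

**Lemma 2.1 (Sumcheck [LFKN92]).** *A claim of degree at most $d$ about $M$ reduces to a point claim about $M$ in $n+1$ rounds. If the input is false, any prover escapes with probability at most $n(n+d)/|\mathbb F|$.*

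We apply the usual protocol to $\Psi(p)=1_A(p)\Phi(p,\widetilde M(p))$, binding the variables from last to first. If $r$ lists the challenges so far, the prover sends $\sum_{p'}\Psi(p',\xi,r)$ for $n+d+1$ fixed values of $\xi$. At the final point $z$ it sends $\widetilde M(z)$, from which the verifier evaluates $\Psi(z)$.

We also use the fact that $\rho$ parallel repetitions of an interactive proof with soundness error $1/2$ have error $2^{-\rho}$ [Gol99, Appendix C].

The Fiat–Shamir transform [FS86] derives challenge $i$ from the oracle's values on the *context* consisting of the statement and the first $i$ prover messages. A counter is appended to obtain enough bits. The following bound is standard (see [BCS16]).

**Lemma 2.2.** *Consider a public-coin protocol with $R$ challenges and soundness error $\varepsilon$ against unbounded provers. Suppose an algorithm queries at most $Q$ contexts, including those needed to verify its output. Then it outputs an accepted proof of a false statement with probability at most $Q^R\varepsilon$.*

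*Proof.* For each $i$, guess the first query that has the $i$-th context of the final proof as a prefix. An interactive prover simulates the algorithm with a lazily sampled oracle. At the $i$-th guessed query it forwards the $i$-th message, preceded by the statement if $i=1$. It installs the verifier's reply as the value of the $i$-th context. If the guesses are right, that context has not been queried before, so the simulation is exact. The guesses are right with probability at least $Q^{-R}$. ∎

## 3 Verifying a Trace

In this section we give an interactive proof for claims about the trace of $G$. The recursion is that of [CHKX26], and the sampling step follows [RVW13, RR20]. We give full proofs because Section 4 depends on the exact form of the messages.

### 3.1 Syndromes and Sampling

Fix $\gamma_1,\dots,\gamma_k\in\mathbb F$ linearly independent over $\mathbb F_2$, and put $\iota(y)=\sum_i y_i\gamma_i$. The *syndrome* of a table $M$ on $\mathbb F_2^a$ is
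$$\mathrm{syn}(M)=\Big(\sum_y\iota(y)^\alpha M(y)\Big)_{0\le\alpha<2\Delta}.$$
For a table on an affine subspace, we first fix affine coordinates on that subspace.

Syndromes have two useful properties. First, by the Vandermonde determinant, at most one table within $\Delta$ rows of $M$ has any given syndrome. Second, by the binomial theorem, replacing $\iota(y)$ by $\iota(y)+u$ acts on syndromes as a linear involution $\mathrm{sh}_u$. In particular, $\mathrm{syn}(M(\cdot+\delta))=\mathrm{sh}_{\iota(\delta)}\mathrm{syn}(M)$.

Let $C$ be a linear claim. We say that $(\sigma,C)$ is *far from* $M$ if no table within $\Delta$ rows of $M$ has syndrome $\sigma$ and satisfies $C$.

**Lemma 3.1 (Sampling).** *Let $M$ be a table on $A$, where $a=\dim A$ is a multiple of $\beta$. There is an $O(k)$-round reduction $\mathsf{Sample}$ with input $(\sigma,C)$, where $C$ is linear of degree $O(k)$. If $a>0$, it outputs an affine subspace $A'\subset A$ of dimension $a-\beta$ and a linear claim about $M|_{A'}$. If $a=0$, it outputs the empty claim. It is complete when $\sigma=\mathrm{syn}(M)$ and $C$ holds. If $(\sigma,C)$ is far from $M$, any prover escapes with probability at most $2/b$.*

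*Proof.* While $a>6\beta$, the parties *fold* the table. Write $M_t(y)=M(y,t)$ for $t\in\{0,1\}$, and let $C$ have weight $W$ and value $v$.

1. The prover sends $\sigma_t=\mathrm{syn}(M_t)$ for $t=0,1$. The verifier checks $\sigma=\sigma_0+\mathrm{sh}_{\gamma_a}\sigma_1$ and sends a uniform $\delta\in\mathbb F_2^{a-1}$.
2. Put $M^\xi(y)=(1+\xi)M_0(y)+\xi M_1(y+\delta)$. The prover sends the polynomial $h(\xi)=\sum_yW(y+\xi\delta,\xi)M^\xi(y)$, by its values at fixed points. The verifier checks $h(0)+h(1)=v$ and sends a uniform $r\in\mathbb F$.
3. They continue with the table $M^r$, the syndrome $\sigma'=(1+r)\sigma_0+r\,\mathrm{sh}_{\iota(\delta)}\sigma_1$, and the claim $C'$ that $\sum_yW(y+r\delta,r)M^r(y)=h(r)$.

After any number of folds, the current table $N$ is related to the original one by
$$N(y)=\sum_{x:\ \psi(x)=y}\omega(x)M(x).\tag{1}$$
Here $\psi$ is a linear surjection over $\mathbb F_2$ and $\omega$ is a product of at most $k$ affine forms. Both are determined by the challenges.

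When folding ends, the dimension is some $a'\le6\beta$. The prover sends a table $N^\circ$, purportedly $N$. The verifier checks that $N^\circ$ has the current syndrome and satisfies the current claim. If $a'>0$, it sends a uniform affine function $\mathbb F_2^{a'-\beta}\to\mathbb F_2^\beta$, with graph $\Gamma$. It outputs $A'=\psi^{-1}(\Gamma)$ and the claim that $N(y)=N^\circ(y)$ for all $y\in\Gamma$. By (1), this is a linear claim about $M|_{A'}$ with weights $\mathrm{eq}(y,\psi(x))\,\omega(x)$. Completeness is immediate.

We show that a fold whose checks pass preserves farness, except with probability $2b^{-2}$. Put $\epsilon_t=\sigma_t+\mathrm{syn}(M_t)$.

*Case 1: there are tables $e_0,e_1$ with syndromes $\epsilon_0,\epsilon_1$ and at most $\Delta$ nonzero rows in total.* The table $M^*$ with halves $M_t+e_t$ has syndrome $\sigma$, so it violates $C$. Hence the honest polynomial for $M^*$ differs from $h$. Except with probability $\eta$ they differ at $r$, and then the fold of $M^*$ violates $C'$. That fold has syndrome $\sigma'$ and is within $\Delta$ rows of $M^r$. It is the only such table, so $(\sigma',C')$ is far from $M^r$.

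*Case 2: there are no such tables.* For a set $E$ of at most $\Delta$ positions, let $V_E$ be the space of syndromes of tables supported on $E$. If farness is lost, then for some $E$,
$$(1+r)\epsilon_0+r\,\mathrm{sh}_{\iota(\delta)}\epsilon_1\in V_E.$$
Unless both $\epsilon_0$ and $\mathrm{sh}_{\iota(\delta)}\epsilon_1$ lie in $V_E$, this holds for at most one $r$. There are at most $2^{k\Delta}$ sets $E$, so such sets contribute probability at most $\eta$.

If both lie in some $V_E$, then $\epsilon_t=\mathrm{syn}(e_t)$ for tables $e_0$ and $e_1$ supported on $E$ and $E+\delta$. Each has at most $\Delta$ nonzero rows, so both are determined before $\delta$ is drawn. Together they have more than $\Delta\ge|E|$ nonzero rows. Hence $\mathrm{supp}(e_0)$ meets $\mathrm{supp}(e_1)+\delta$, which has probability at most $\Delta^2/2^{a-1}\le b^{-2}$.

There are at most $k\le b/2$ folds, so farness survives except with probability $1/b$. If it survives and $N^\circ$ passes the checks, then $N^\circ$ differs from $N$ in more than $\Delta$ rows. This is impossible when $a'=0$. Otherwise each wrong row lies in $\Gamma$ with probability $1/b$, and any two of these events are independent or mutually exclusive. By Chebyshev's inequality, $\Gamma$ misses all wrong rows with probability at most $b/\Delta=1/b$. ∎

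### 3.2 The Recursive Protocol

For a table $X:A\to\mathbb F^s$ of start states, define the table of traces
$$\mathrm{Tr}_j(X)(p,\tau)=G^\tau(X(p)),\qquad \tau\in\{0,1\}^{j\beta}.$$
The reduction $\mathsf{Reduce}(j,A,C)$ turns a claim $C$ about $\mathrm{Tr}_j(X)$ into a linear claim about $X$. For $j=0$ it is the sumcheck protocol.

For $j\ge1$, define the checkpoints $Z_c(p)=G^{cb^{j-1}}(X(p))$ for $0\le c<b$. In steps 1 and 4 below, we view $Z$ as a table on $A$ with rows in $\mathbb F^{bs}$. In step 3, we view it as a table on $A\times\{0,1\}^\beta$, so that $\mathrm{Tr}_{j-1}(Z)=\mathrm{Tr}_j(X)$. Linear claims translate between the two views.

1. The prover sends $\sigma=\mathrm{syn}(Z)$.
2. The verifier sends a uniform point $z$, and the prover sends $v_c=\widetilde Z_c(z)$ for all $c$. Let $C_{\rm pt}$ be the conjunction of these point claims. Let $C_{\rm link}$ be the following claim about the table of traces $U$:
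$$\sum_{p\in A}\mathrm{eq}(z,p)\,G\big(U(p,c,1\dots1)\big)=v_{c+1}\qquad(0\le c<b-1).$$
3. They run $\mathsf{Reduce}(j-1,\,A\times\{0,1\}^\beta,\,C\wedge C_{\rm link})$ and obtain a claim $C_Z$ about $Z$.
4. They run $\mathsf{Sample}$ on $(\sigma,\,C_{\rm pt}\wedge C_Z)$.
5. If $\dim A>0$, step 4 gave a claim $C'$ about $Z|_{A'}$. This is also a claim about $\mathrm{Tr}_j(X|_{A'})$, and they run $\mathsf{Reduce}(j,A',C')$.
6. The verifier outputs the claim $\widetilde X(z)=v_0$, conjoined with the output of step 5 if there is one.

**Lemma 3.2.** *Let $j\le m$, $x\in\mathbb F^s$, and $Y(\tau)=G^\tau(x)$ for $\tau\in\{0,1\}^{j\beta}$. Claims about $Y$ of degree $O(k)$ and efficient size have a public-coin proof with $2^{O(m)}$ rounds, an efficient verifier, perfect completeness and soundness error $1/2$. All claims arising in it have degree $O(k)$ and efficient size.*

*Proof.* Run $\mathsf{Reduce}$ on the table whose only row is $x$, and check the output directly. Completeness is clear. The quantity $2j+(\dim A)/\beta$ starts at no more than $2m$ and drops by one in each recursive call. So there are fewer than $2^{2m+1}$ invocations, each with $O(k)$ rounds of its own.

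The output of an invocation is a conjunction of at most $m+1$ point claims about restrictions of $X$. The weights output by $\mathsf{Sample}$ do not depend on its input claim. The input of an invocation is a conjunction of at most $m$ link claims with either the original claim or one output of $\mathsf{Sample}$. This gives the bounds on degree and size.

For soundness, we prove the following by induction on the recursion. For *every* table $X$ such that $C$ fails for $\mathrm{Tr}_j(X)$, the escape probability is at most $3/b$ times the number of invocations. Since $3\cdot2^{2m+1}/b<1/2$, this suffices. The case $j=0$ is Lemma 2.1.

Let $j\ge1$. We may assume $v_0=\widetilde X(z)$, since otherwise the output is false. Let $Z^*$ be the table within $\Delta$ rows of $Z$ that has syndrome $\sigma$, if there is one. It is fixed before $z$ is drawn. We first show that, apart from the permitted errors, the input of step 4 is far from $Z$. This is immediate if $Z^*$ does not exist or violates $C_{\rm pt}$. Otherwise there are two cases.

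- If $Z^*=Z$, then $C$ fails for $\mathrm{Tr}_{j-1}(Z^*)$.
- If $Z^*\ne Z$, then one of the equations $Z^*_0=X$ and $Z^*_{c+1}=G^{b^{j-1}}\circ Z^*_c$ fails. Except with probability $\eta$, the multilinear extensions of its two sides differ at $z$. It is then not the first equation, because $\widetilde{Z^*_0}(z)=v_0=\widetilde X(z)$. So $C_{\rm link}$ fails for $\mathrm{Tr}_{j-1}(Z^*)$.

In both cases, apply the induction hypothesis to step 3 with $Z^*$ as the table of start states. It shows that the verifier rejects or $Z^*$ violates $C_Z$, which gives farness.

By Lemma 3.1, except with probability $2/b$, the verifier then rejects or $C'$ is false. The induction hypothesis for step 5 finishes the proof. ∎

## 4 Deterministic Computations

In this section we prove our main result.

**Theorem 4.1.** *There is a complete IVC scheme in the random oracle model whose proof length, update time and verification time are*
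$$\mathrm{poly}(\lambda,S)\cdot2^{O((\log T)^{2/3})}.$$
*Any algorithm that makes at most $2^\lambda$ oracle queries, with no bound on its running time, outputs a false or stuck tuple with probability at most $2^{-\lambda}$.*

For $T\le\lambda^{\sqrt{\log\lambda}}$, the second factor is polynomial in $\lambda$. The adversary may choose $F$ and $x_0$ after querying the oracle.

The challenge is that proving a long block takes many updates, so each proof must carry unfinished work. To rule out stuck tuples, that work must be certified too. We therefore look for a class of statements that is closed under proving, in the sense that the prover's messages are again statements of the class.

### 4.1 Statistics and Tasks

A *statistic* of tables $Y$ on $\{0,1\}^n$ is a triple $\theta=(e,L,\Phi)$, where $0\le e\le n$, $L$ is a matrix of polynomials, and $\Phi$ is a polynomial map. Its value is
$$\theta(Y)=\sum_{p\in\{0,1\}^{n-e}}\Phi(p,N(p)),\qquad N(p)=\sum_{q\in\{0,1\}^e}L(p,q)Y(p,q).\tag{2}$$
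Its *size* is the size of the circuits for $L$ and $\Phi$, counting inputs and outputs. Its *degree* is the larger of their total degrees. Linear functionals of $Y$ are statistics. Statistics with the same $e$ can be concatenated, which adds their sizes.

A *task of level $j$* is a pair $(x,\theta)$, where $\theta$ is a statistic on $\{0,1\}^{j\beta}$ of size at most $B_j$ and degree at most $d_j$. Its *answer* is $(G^{b^j}(x),\theta(Y))$, where $Y(\tau)=G^\tau(x)$. A task is *plain* if $\theta$ is the zero statistic. The bounds $B_j$ and $d_j$ come from the next lemma.

**Lemma 4.2 (Closure).** *There are efficient bounds $B_j$, bounds $d_j=O(mk)$, and a number $R=2^{O(m)}$ independent of $\rho$, such that the following holds for $1\le j\le m$.*

1. *The answer to a level-$j$ task has a public-coin proof with fewer than $R$ prover messages, an efficient verifier, perfect completeness and soundness error $2^{1-\rho}$.*
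2. *The answer, and each honest message, can be computed efficiently from the answers to $b$ tasks of level $j-1$. Each of these subtasks is computed efficiently from the task, the challenges so far, and the answer to the preceding subtask.*

*Proof.* Let the claimed answer be $(y,v)$. The protocol has two phases.

In the first phase, the parties run sumcheck on the claim $(\Phi,v)$ about the table $N$ of (2). The resulting point claim, at a point $z$, is a linear claim about $Y$ with weight $\mathrm{eq}(z,p)L(p,q)$. A second sumcheck reduces it to a point claim about $Y$.

In the second phase, they conjoin this point claim with $G(Y(1\dots1))=y$ and run $\rho$ parallel copies of Lemma 3.2. The soundness error is at most $2\eta+2^{-\rho}\le2^{1-\rho}$. We put empty challenges between consecutive prover messages. This proves part 1.

*Every message is a statistic of $Y$.* Consider a sumcheck on a table $N$ of the form (2), with any indicator absorbed into $L$ and $\Phi$. The value sent for $\xi$ is
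$$\sum_{p'}\Phi\Big((p',\xi,r),\ \sum_{p'',q}\mathrm{eq}((\xi,r),p'')\,L(p',p'',q)\,Y(p',p'',q)\Big).\tag{3}$$
This is a statistic, and the last message $\widetilde N(z)$ is linear in $Y$. Formula (3) covers both sumchecks of the first phase. It also covers those at the bottom of $\mathsf{Reduce}$, where the honest table is $Y|_A$, so that $e=0$ and $L$ is $1_A$ times the identity matrix.

Every other message is a linear functional of an honest checkpoint table $Z$ or of one of its folds. The rows of $Z$ are the rows $Y(p,c,0\dots0)$ with $p\in A$. By (1), such a message is a linear functional of $Y$.

Its weight has degree $O(k)$. This follows from Lemma 3.2 and (1), except for the weights $\iota(y)^\alpha$ in syndromes. On Boolean inputs, $\iota(y)^{2^i}=\sum_l y_l\gamma_l^{2^i}$ is linear. Expanding $\alpha$ in binary therefore gives a weight of degree at most $2\beta+1$.

The shape of the recursion does not depend on the challenges. So in each round, all $\rho$ copies use the same $e$, and their statistics can be concatenated.

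*Splitting a statistic.* Fix the leading $\beta$ bits of the index to a value $c$. This selects the trace of length $b^{j-1}$ that starts at $x_c=G^{cb^{j-1}}(x)$.

If $e\le(j-1)\beta$, then $\theta(Y)$ is the sum of the $b$ statistics obtained by this substitution. Otherwise $p$ has fewer than $\beta$ bits, and each $N(p)$ is a sum of linear functionals of the shorter traces, one from each trace that it covers. We compute these functionals, add them up, and apply $\Phi$.

In either case we need one statistic for each $c$. The answer to subtask $c$ also supplies $x_{c+1}$, and the last one supplies $G^{b^j}(x)$. Splitting does not increase the degree beyond $\max(\deg\theta,1)$, and it multiplies the size by at most a constant.

*The bounds.* Statistics of the second phase depend on $G$ and the challenges, but not on $\theta$. They have efficient size and degree $O(k)$. Choose an efficient $B_m\ge s^2+k$ and $d_m=O(k)$ that bound them, even after splitting.

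By (3), statistics of the first phase have degree at most $d_j+k+1$ and size $O((d_j+k)B_j)$. We may therefore set
$$d_{j-1}=d_j+k+1,\qquad B_{j-1}=O(mk)\cdot B_j.$$
Then $d_0=O(mk)$, and $B_0=2^{O(m\log m)}B_m$ is efficient. ∎

The first phase is deliberately not repeated. It removes $\theta$ from the statement before the $\rho$ repetitions begin. Without it, sizes would grow by a factor of $\rho$ at every level.

### 4.2 Certificates and Snapshots

A *certificate* for a task is a claimed answer together with a Fiat–Shamir proof for the protocol of Lemma 4.2, padded to $R$ challenges. The statement in each context includes $G$, the level, the task and the claimed answer. At level 0 there is no proof, and the verifier recomputes the answer. A certificate is *true* if its answer is correct.

Put $K=Rb$. After padding with plain tasks, the honest prover for a task $\Theta$ of level $j\ge1$ issues exactly $K$ subtasks in sequence. Given any well-formed answers to the first $i$ subtasks, we can efficiently *replay* this prover, recomputing its challenges from the oracle. Replay yields subtask $i+1$ if $i<K$, and a certificate for $\Theta$ if $i=K$. If the supplied answers are correct, this certificate is true and accepted.

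For a task $\Theta$ of level $j$ and $0\le u<K^j$, we define a *snapshot at $u$* recursively. At level 0 it is empty. For $j\ge1$, write $u=iK^{j-1}+u'$ with $0\le u'<K^{j-1}$. The snapshot consists of certificates for the first $i$ subtasks of $\Theta$ and a snapshot at $u'$ for subtask $i+1$.

A snapshot holds at most $jK$ certificates, and the snapshot at 0 holds none. It is *valid* if each certificate is accepted for the subtask that replay assigns to it. Validity can be checked efficiently.

To *advance* a snapshot of level 0, compute the certificate directly. To advance a snapshot of level $j\ge1$, advance its inner snapshot. If that produces a certificate, append it to the list. Then start an empty snapshot for the next subtask or, if the list now has $K$ entries, return the certificate for $\Theta$ given by replay.

**Lemma 4.3.** *Advancing is efficient. Applied to a valid snapshot at $u$ whose certificates are true, it gives a valid snapshot at $u+1$ whose certificates are true. If $u+1=K^j$, it instead gives a true, accepted certificate for $\Theta$.*

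*Proof.* We use induction on $j$, the case $j=0$ being immediate. By the induction hypothesis, the inner snapshot either stays valid with true certificates or becomes a true, accepted certificate. Existing answers do not change, so replay assigns the same subtasks as before. If the list is complete, all $K$ answers are correct, so replay returns a true, accepted certificate. There is at most one replay per level. ∎

### 4.3 The Scheme

We describe the scheme for $G$. One update for $F$ consists of $D$ updates for $G$. Write the time as $t=\sum_{j<m}t_jb^j$ in base $b$. For each level $j<m$, the proof $\pi_t$ contains:

- a list of $t_j$ certificates for plain tasks of level $j$;
- a snapshot at $R^j\cdot(t\bmod b^j)$ for one further plain task of level $j$.

The tasks in the lists form a chain, ordered from the highest level to the lowest. The first starts at $x_0$, and each later one starts at the state claimed by its predecessor. The task of the level-$j$ snapshot starts at the state reached after the lists of levels $\ge j$.

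$\mathsf{Verify}$ checks this format, all certificates and all snapshots. It also checks that the chain ends at the claimed state $y$.

$\mathsf{Update}$ advances the level-$j$ snapshot $R^j$ times, for each $j$. Since $K^j=R^jb^j$, this snapshot becomes a certificate exactly when $b^j$ divides $t+1$. For the largest such $j$, $\mathsf{Update}$ appends the certificate to list $j$, empties the lists below $j$, and resets the snapshots of levels $\le j$.

*Proof of Theorem 4.1.* A proof contains at most $mb+m^2K$ certificates. An update performs at most $mR^m$ advances, and $R^m=2^{O(m^2)}=b^{O(1)}$. So all costs are efficient.

Call a proof *good* if it is accepted and all its certificates are true. The chain of a good proof covers exactly $t$ steps, so it ends at $G^t(x_0)$. The empty proof at time 0 is good. Updates preserve goodness, by Lemma 4.3 and because the lists follow the carries of a base-$b$ counter. Hence the scheme is complete, and a good proof is neither false nor stuck.

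It remains to bound the probability of an accepted proof that is not good. Including its replays, $\mathsf{Verify}$ queries at most $Q_0=3m^2R^2b$ contexts. Neither $R$ nor $Q_0$ depends on $\rho$, so we may set
$$\rho=\lambda+1+R\lceil\log_2(2^\lambda+Q_0)\rceil .$$
Given an adversary, run $\mathsf{Verify}$ on its output. This reconstructs the task of every certificate. Then output a certificate that is not true, if there is one. Finding it needs no further oracle queries. By Lemmas 2.2 and 4.2, this yields an accepted certificate with probability at most
$$(2^\lambda+Q_0)^R\,2^{1-\rho}\le2^{-\lambda}.\qquad∎$$

If we require only completeness and soundness, the unfinished work need not be certified, and the bound improves.

**Corollary 4.4.** *There is a complete IVC scheme with costs $\mathrm{poly}(\lambda,S)\cdot2^{O(\sqrt{\log T})}$ in which $2^\lambda$ queries produce a false tuple with probability at most $2^{-\lambda}$. Its costs are polynomial for $T=\lambda^{O(\log\lambda)}$.*

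*Proof.* Take $\beta=2m+4$, with $m\ge4$ least such that $b^m>DT$. Section 3 uses only $\beta\ge2m+4$ and $2k\le b$, which still hold. We use only plain tasks, so each message is a statistic of efficient size. A statistic can be evaluated in one pass over the trace, with one accumulator for each sum in (2). A level-$j$ certificate can therefore be produced in $R$ passes with efficient memory.

Replace each snapshot by the memory of this prover, advance it by $R$ rows per update, and let $\mathsf{Verify}$ ignore it. The certificate is again ready after $b^j$ updates. Soundness uses only the chain and follows as above. ∎

## 5 Nondeterministic Computations

We now let the step circuit read a witness, so that $x_t=F(x_{t-1},w_t)$. The algorithm $\mathsf{Update}$ receives only the current $w_t$ and may be randomized. We require only that an honest final proof be accepted with probability at least $9/10$. Throughout this section $T$ is polynomial in $\lambda$, and all algorithms run in polynomial time.

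A *straight-line extractor* receives an adversary's statement $(F,x_0,T,y)$, its proof, the list of its oracle queries, and access to $H$. The scheme is *knowledge sound* if one such extractor works for all polynomial-time adversaries. That is, with all but negligible probability, the proof is rejected or the extractor outputs witnesses leading from $x_0$ to $y$.

**Theorem 5.1.** *Assume that one-way functions exist. There are step circuits of a fixed polynomial size in $\lambda$ for which the following holds. Suppose a scheme encodes each configuration $(x_t,\pi_t)$ in $\ell$ bits, and its verifier makes at most $q\ge1$ queries. If $T\ge500q\ell^2$, the scheme is not knowledge sound.*

*In particular, no knowledge-sound scheme has $\ell,q\le\mathrm{poly}(\lambda,|F|)\cdot T^\alpha$ for a constant $\alpha<1/3$.*

Some assumption is necessary, since empty proofs suffice if $\mathrm{P}=\mathrm{PSPACE}$.

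As in [HN23], our adversary runs part of the computation with a private oracle. The difficulty is that later steps may repeat those queries, and the adversary's handling of the repeats could reveal the witness. We deal with this in two ways. Queries that are likely to occur are learned in advance by rehearsal. The private oracle also stays in use until the configuration has almost no information left about the hidden block.

### 5.1 The Adversary

One-way functions imply universal one-way hash functions $h_\kappa:\{0,1\}^{2n}\to\{0,1\}^n$ with $\lambda\le n\le\mathrm{poly}(\lambda)$ [Rom90]. For uniform masks $\mu_0,\dots,\mu_\lambda$, define
$$u_0=0,\qquad u_t=h_\kappa(u_{t-1}\oplus\mu_{\nu(t)},\,w_t),$$
where $2^{\nu(t)}$ is the largest power of 2 dividing $t$. Shoup [Sho00] proved that this chain is again universal one-way. That is, a polynomial-time algorithm that fixes $w=(w_1,\dots,w_T)$ before seeing the keys $(\kappa,\mu)$ finds $w'\ne w$ with the same $u_T$ only with negligible probability. Our circuit $F$ performs one step of this chain on the state $(t,u_t)$. Note that $\ell\ge n$.

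Let $Q$ bound the total number of queries made by all $T$ updates. Divide the first $500q\ell^2$ steps into $10q$ *windows*, each consisting of $50\ell$ *blocks* of $\ell$ steps. The adversary chooses uniform keys, a uniform witness $w$, a uniform window, and a uniform block in that window.

Call that block the *head*, the rest of the window the *tail*, and all later steps the *future*. The adversary lazily samples a private random function $H'$ and runs $\mathsf{Update}$ as follows.

1. It runs all steps before the head with $H$.
2. It rehearses the head $10Q$ times with $H$, each time from the same configuration and with fresh witnesses and coins. Let $P$ be the set of all points queried so far. It records their answers.
3. It runs the head, using the recorded answers on $P$ and $H'$ elsewhere. Let $P_1$ be the set of points outside $P$ that the head queries.
4. It runs the tail in the same way. Let $P_2$ be the set of points outside $P$ that the tail queries.
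5. It runs the future, using $H'$ on $P_2$ and $H$ elsewhere, and outputs the final state and proof.

### 5.2 Analysis

**Lemma 5.2.** *Any polynomial-time straight-line extractor finds a valid witness only with negligible probability.*

*Proof.* Fix $H$, $H'$, the keys, the position of the head, the extractor's coins, and all randomness other than the head's witness and coins. Stages 1 and 2 are then fixed, and stages 3 and 4 make no queries to $H$. Stages 4 and 5 are determined by the $\ell$-bit configuration at the end of the head. So the extractor has at most $2^\ell$ possible outputs.

The head's witness is still uniform on $n\ell$ bits. Hence the extractor outputs $w$ with probability at most $2^{\ell-n\ell}$. Any other valid witness collides with $w$. Since $w$ is independent of the keys and the whole experiment runs in polynomial time, Shoup's theorem makes this event negligible as well. ∎

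**Lemma 5.3.** *The adversary's proof is accepted with probability at least $3/5$.*

*Proof.* Consider an ideal experiment in which the future uses $H'$ on all of $P_1\cup P_2$. Let $H^*$ equal $H'$ on this set and $H$ elsewhere. Every query in the experiment is answered consistently with $H^*$, and every new point receives a fresh uniform value. So $H^*$ is uniform and independent of the witnesses, the coins and the position of the head. The main run is thus an honest run under $H^*$.

Run $\mathsf{Verify}$ with $H^*$ as well. The real proof is accepted under $H$ unless one of the following three events occurs in the ideal experiment.

*The verifier rejects.* By completeness, this has probability at most $1/10$.

*The verifier queries $P_1\cup P_2$.* The main run queries each point of this set for the first time in the chosen window. The main run and the verifier's queries are independent of which window was chosen. The probability is therefore at most $q/(10q)=1/10$.

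*The future queries $P_1$.* Condition on $H^*$, the keys, the window, and all witnesses and coins of the main run outside the window. Let $U_1,\dots,U_{50\ell}$ be the randomness of the window's blocks, and let $c$ be the configuration at its end. The future's queries form a set $\Lambda(c)$ of size at most $Q$. By the chain rule for mutual information,
$$\sum_i I(c;U_i\mid U_{<i})\le\ell .$$
Let $i$ be the index of the head. Let $c'$ be sampled independently from the distribution of $c$ given $U_{<i}$. By Pinsker's and Jensen's inequalities, the statistical distance between $(i,U_{\le i},c)$ and $(i,U_{\le i},c')$ is at most $\sqrt{(\ln2)/100}<1/10$.

The event implies that some point of $\Lambda(c)$ is queried by the head but by no rehearsal. This condition depends only on $(i,U_{\le i},c)$ and the independent randomness of the rehearsals. So replacing $c$ by $c'$ changes its probability by at most $1/10$.

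Given $i$, $U_{<i}$ and $c'$, the head and the rehearsals are independent and identically distributed. A point that each queries with probability $p$ is queried only by the head with probability $p(1-p)^{10Q}\le1/(10Q)$. Summing over $\Lambda(c')$ gives at most $1/10$. The third event therefore has probability at most $2/10$.

The three events together have probability at most $2/5$. ∎

Lemmas 5.2 and 5.3 prove the first part of Theorem 5.1. For the second part, take $T$ to be a sufficiently large power of $\lambda$.

## 6 Related Work

**Incrementally verifiable computation.** Recursive composition [Val08, BCCT13] relies on knowledge assumptions or a nonstandard use of the oracle. Maller, Mohnblatt and Zapico [MMZ25] support it in a stronger model with a signing oracle. IVC for deterministic computations is known from learning with errors [DGKV22, PP22], and IVC for NP from obfuscation and further assumptions [DJJKMS25]. These schemes depend better on $T$ than ours, but none uses only a random oracle.

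The closest positive result is that of Choudhuri et al. [CHKPRR19], who make counting satisfying assignments incrementally verifiable in the random oracle model. They treat sumcheck messages as smaller instances of the problem being proved and keep a stack of proofs. Our snapshots follow that idea. Their method is specific to sums of low-degree polynomials, whereas Lemma 4.2 provides such a recursion for any iterated circuit. Bitansky and Gerichter [BG20] studied the requirement that accepted proofs be extendable, under the name incremental completeness. We achieve it against query-bounded adversaries.

**Doubly efficient proofs.** Combining checksums with sampling to verify bounded-space computations goes back to Reingold, Rothblum and Rothblum [RRR16]. It was improved by Berger et al. [BGHK25] and then by Chen et al. [CHKX26], whose verifier has overhead $2^{O(\sqrt{\log T})}$ and whose prover runs in time polynomial in $T$. Section 3 does not improve their verifier. Its role is to make every message a statistic, which gives the small-memory prover and the closure property that IVC needs. Folding after a random shift comes from Rothblum and Rothblum [RR20].

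**Impossibility results.** Theorem 4.1 is consistent with [BCG24], because none of our certified statements involves the oracle. It is consistent with [HN23], because our prover receives no witness. For straight-line knowledge soundness, Theorem 5.1 dispenses with both the zero-knowledge and the freshness assumption of [HN23]. Learning likely queries by sampling is a technique of Impagliazzo and Rudich [IR89].

## 7 Conclusion

A random oracle alone suffices for incrementally verifiable deterministic computation, with fixed polynomial costs for all polynomial running times. It does not suffice for nondeterministic computation with straight-line extraction, if one-way functions exist.

Two cases remain outside these results. Our overhead is subpolynomial in $T$ but not polylogarithmic, so we do not obtain polynomial costs for exponentially long computations. Our impossibility theorem does not cover nondeterministic schemes that offer only plain soundness, or whose extractors rewind the adversary or inspect its code.
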